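\documentclass{article}

\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\ta}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\en}[1]{|\!|\!|#1|\!|\!|}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}

\begin{document}

\title{The Energy of Short Beams on a Moving Water Surface -- with Applications to the Growth of Sobolev Norms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that still water is nonlinearly unstable in high Sobolev norms. For irrotational gravity water waves in three space dimensions, on every rectangular torus and at every finite or infinite depth, there are smooth solutions whose $H^s$ norm grows from $\eps$ to $1/\eps$ within a time $\bigO(\eps^{-2}|\log\eps|)$, while their low norms remain small. We first show that the energy of a short beam riding on a given solution is the energy of the underlying ray, in analogy with Sbierski's characterisation of the energy of Gaussian beams on Lorentzian manifolds. We then show that two crossed standing waves of small amplitude create a stagnation point at which rays are exponentially blue-shifted. A beam placed at this point carries the energy to high frequencies.
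\end{abstract}

\tableofcontents

\section{Introduction}

Part I of this paper studies short waves that ride on the surface of a moving fluid. The fluid is ideal and irrotational and fills the region $\{-h<x_3<\eta(t,x)\}$, where $x\in\R^2$ and $0<h\le\infty$. Gravity is normalised to one and there is no surface tension. If $\psi$ denotes the velocity potential on the surface, the equations of motion for $u=(\eta,\psi)$ are \cite{Zak,CS}
\begin{equation}
\label{ww}
\partial_t\eta=G(\eta)\psi\;,\qquad
\partial_t\psi=-\eta-\frac12|\nabla\psi|^2+\frac{\big(G(\eta)\psi+\nabla\eta\cdot\nabla\psi\big)^2}{2(1+|\nabla\eta|^2)}\;,
\end{equation}
with $G(\eta)$ the Dirichlet--Neumann operator. We consider periodic solutions with wave vectors in a lattice $\Gamma\subset\R^2$, and $\eta$ always has mean zero. We set
\begin{equation*}
\|f\|_s^2:=\sum_{k\in\Gamma\setminus0}|k|^{2s}|\hat f_k|^2\;,\qquad \|u\|_s^2:=\|\eta\|_s^2+\|\psi\|_s^2\;.
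\end{equation*}
Thus the irrelevant mean of $\psi$ is not counted.

A short wave exchanges energy with a time-dependent background, so its own energy is not conserved. Sbierski \cite{Sb} met the same difficulty for the wave equation on spacetimes without a timelike Killing vector field. He showed, by means of an approximate conservation law, that the energy of a Gaussian beam follows the energy of its null geodesic. Blue-shifted geodesics then rule out uniform energy bounds. We carry this idea over to \eqref{ww}. In Theorem \ref{beam} we show that
\begin{equation}
\label{slogan}
\text{energy of the beam at time $t$}\;\approx\;\text{intrinsic frequency of its ray at time $t$}
\end{equation}
on any finite time interval, and in Theorem \ref{amplify} we derive a consequence for the nonlinear system.

In Part II we use this to answer a basic question about \eqref{ww}: \emph{can a smooth periodic solution that starts arbitrarily close to rest become arbitrarily large in a Sobolev norm?} The conserved energy keeps the lowest norms small, so such growth is a transfer of energy to high frequencies. Our main result is that this transfer does occur.

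\begin{theorem}
\label{main}
Let $\Gamma=d_1\Z\times d_2\Z$ with arbitrary $d_1,d_2>0$, and let $0<h\le\infty$. There is an $s_0$ such that for every $s\ge s_0$ there are $C,\eps_0>0$ with the following property. For every $0<\eps\le\eps_0$ there is a smooth solution $u$ of \eqref{ww} on an interval $[0,T]$, with $T\le C\eps^{-2}|\log\eps|$, such that
\begin{equation*}
\|u(0)\|_{s+\frac12}\le\eps\;,\qquad\|u(T)\|_s\ge\frac1\eps\;,\qquad\sup_{0\le t\le T}\|u(t)\|_{s/4}\le C\eps^{\frac12}\;.
\end{equation*}
\end{theorem}

Let us comment on the statement.
\begin{enumerate}
\item No arithmetic condition is imposed on the periods or on the depth.
\item The norm propagated by the Cauchy theory \cite{ABZ14} adds to $\|u\|_s$ the $H^{s-1/2}$ norm of the surface velocity. It is bounded below by $\|u\|_s$ and, for small data, above by a multiple of $\|u\|_{s+1/2}$. Hence it grows as well.
\item The more precise Theorem \ref{precise} gives amplification by any fixed factor within a time $\bigO(\eps^{-2})$. On the square torus, therefore, no estimate $\|u(t)\|_s\le C\eps$ for all data of size $\eps$ can hold on a time scale longer than $\eps^{-2}$.
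\item The growth is arbitrarily large, but it takes place in finite time. We do not construct a single orbit that is unbounded as $t\to\infty$, and we do not treat two-dimensional fluids. See Section \ref{open}.
\end{enumerate}

\subsubsection*{Outline of the paper}

Section \ref{review} reviews earlier work, Section \ref{idea} explains the mechanism, and Section \ref{physics} relates it to the physics literature. Section \ref{notation} fixes notation and states the standard results that we use.

Part I treats beams on a general background. We linearise the equations in Section \ref{lin}, construct the beams and determine their energy in Section \ref{construction}, and pass to the nonlinear system in Section \ref{nonlinear}. In Part II we choose the background. Sections \ref{apriori} and \ref{persist} control it for a long time, Section \ref{blue} exhibits the blue-shift, and Section \ref{conclusion} completes the proof. The appendix contains a normal form computation.

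\subsection{A brief review of earlier work}
\label{review}

The growth of Sobolev norms for Hamiltonian equations on tori is one of the problems posed by Bourgain \cite{Bo}. For the cubic Schr\"odinger equation on $\T^2$, Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} constructed arbitrarily small solutions that become arbitrarily large. Guardia and Kaloshin \cite{GK} estimated the time needed. These proofs pass the energy along a chain of resonant Fourier modes. Theorem \ref{main} is the counterpart of \cite{CKSTT} for water waves, although its mechanism is different.

For \eqref{ww} itself, most results go in the direction of stability. Small localised data on $\R^2$ disperse \cite{GMS,Wu11}. Periodic solutions of size $\eps$ in infinite depth exist for a time of order $\eps^{-2}$ \cite{Zh}. For two-dimensional fluids they remain of size $\eps$ for a time of order $\eps^{-3}$ \cite{BFP}. By remark 3 above, this last estimate has no three-dimensional analogue.

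The work closest to ours is that of Maspero and Murgante \cite{MM} and of Langella, Maspero, Murgante and Terracina \cite{LMMT}. The first paper proves growth for a quasilinear fractional Schr\"odinger equation on the circle, using paradifferential normal forms and a positive commutator estimate. The idea that a few low modes can generate a transport field which drives the high modes is due to that paper. The second proves growth for two-dimensional gravity water waves \emph{with constant vorticity}. To our knowledge, arbitrarily large growth from small data was not known for irrotational gravity water waves, in any dimension.

Short-wave instabilities at hyperbolic stagnation points are classical for the Euler equations without a free surface \cite{FV,LH}. For the passage from Lagrangian stretching to nonlinear growth in that setting, see Koch \cite{Ko} and, for generic data, Alazard and Said \cite{AS}.

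\subsection{Beams as obstructions to stability}
\label{idea}

The group velocity of a gravity wave tends to zero as its frequency tends to infinity. A very short beam therefore stays with the fluid particles on which it starts, and its wave vector is stretched by the surface flow. A stagnation point at which this flow contracts plays the role that a blue-shifted horizon generator plays in \cite{Sb}.

To produce such a point we take, on the square torus, the approximate solution
\begin{equation*}
\eta\approx A\,(\cos x_1\cos\omega t-\cos x_2\sin\omega t)\;,\qquad A\sim\eps\;,
\end{equation*}
which we call the \emph{pump}. By symmetry the origin is a stagnation point. To first order in $\eps$ the particles only oscillate. To second order they drift, and the drift is hyperbolic at the origin. The frequency of a ray located there grows like $e^{c\eps^2t}$.

We need the pump to persist for a time $\eps^{-2}\log\rho$, where $\rho\gg1$ is the desired blue-shift factor. For a quasilinear system this is the main difficulty, since normal form transformations lose derivatives. We avoid it by arguing by contradiction. If no small solution grows, then we have a bound in $H^s$, and the loss of a fixed number of derivatives costs only a fixed power of $\rho$. Moreover, the pump occupies the modes of lowest frequency. Conservation of energy and approximate conservation of wave action then keep it in these modes. Once the pump is under control, a beam of sufficiently high frequency contradicts the assumed bound.

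\subsection{Short waves on currents in the physics literature}
\label{physics}

The exchange of energy between short waves and long waves was studied by Longuet-Higgins and Stewart \cite{LS}. The rule that energy divided by intrinsic frequency is conserved along rays is due to Whitham \cite{Wh} and to Bretherton and Garrett \cite{BG}. Theorem \ref{beam} is a rigorous form of this rule on an arbitrary smooth solution of \eqref{ww}. The second order drift of the particles is the Stokes drift. The cellular surface flow generated by two crossed standing waves has been studied experimentally in \cite{Fi,Fr}.

\subsection{Notation and standard results}
\label{notation}

Except in the deduction of Theorem \ref{main} from Theorem \ref{precise}, we assume that the shortest non-zero vectors of $\Gamma$ have length one. Then $\|\cdot\|_s$ increases with $s$. Integrals over the torus are taken with respect to the measure of total mass one. We write
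\begin{equation*}
G_0:=G(0)=|D|\tanh(h|D|)\;,\qquad\omega_k:=\sqrt{|k|\tanh(h|k|)}\;,\qquad\omega:=\sqrt{\tanh h}\;,
\end{equation*}
with $\tanh\infty=1$. The vertical and horizontal velocities at the surface, the material derivative and the Taylor coefficient are
\begin{equation*}
B:=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2}\;,\qquad V:=\nabla\psi-B\nabla\eta\;,\qquad D_t:=\partial_t+V\cdot\nabla\;,\qquad\ta:=1+D_tB\;.
\end{equation*}
We use the following known facts.

\begin{enumerate}[(W1)]
\item (\cite{CS,La13,BMV}) For every integer $\sigma\ge4$, the map $(\eta,\psi)\mapsto G(\eta)\psi$ is analytic from a neighbourhood of zero in $H^\sigma\times H^\sigma$ to $H^{\sigma-1}$. Its Taylor series begins with
\begin{equation*}
G_0\psi-G_0(\eta G_0\psi)-\dv(\eta\nabla\psi)\;.
\end{equation*}
Its derivative with respect to $\eta$ in the direction $\zeta$ is $-G(\eta)(B\zeta)-\dv(V\zeta)$.

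\item (\cite{La05,AM}) For smooth $\eta>-h$, the operator $G(\eta)$ is a non-negative, symmetric, classical pseudodifferential operator of order one, depending smoothly on parameters. Its principal symbol is
\begin{equation*}
\ell(x,\xi)=\sqrt{(1+|\nabla\eta|^2)|\xi|^2-(\nabla\eta\cdot\xi)^2}\;\ge|\xi|\;.
\end{equation*}

\item There is a $c_*>0$ such that smooth data with $\|u(0)\|_6<c_*$ give rise to a unique smooth solution of \eqref{ww}, which can be continued for as long as $\|u(t)\|_6\le c_*$. This is local well-posedness together with persistence of regularity. See \cite{Wu99,La05,ABZ14}, \cite{ABZ16} for a setting that includes periodic data, and \cite{dP} for the continuation criterion.

\item (\cite{Zak,CS}) The system is Hamiltonian, $\partial_t\eta=\delta H/\delta\psi$ and $\partial_t\psi=-\delta H/\delta\eta$, with conserved energy $H=\frac12\int(\eta^2+\psi\,G(\eta)\psi)$.
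\end{enumerate}

Throughout, $\sigma\ge6$ is a fixed integer; in Part II it is the one provided by Lemma \ref{nf}. We write \eqref{ww} as $\partial_tu=X(u)$. By (W1), after decreasing $c_*$, we may assume that on the ball $\|u\|_\sigma\le c_*$ the maps $X$, $B$ and $V$ are analytic with values in $H^{\sigma-1}$, that their first few derivatives are bounded, and that $\frac12\le\ta\le2$.

\section{Part I: Beams on a moving water surface}

In this part $u$ is a fixed smooth solution of \eqref{ww} on a compact interval $[0,T]$, with $\|u(t)\|_\sigma\le c_*$. We abbreviate $G=G(\eta)$. Constants may depend on $u$ and $T$, but never on the frequency parameter $\lambda$.

\subsection{The linearised equations}
\label{lin}

For a perturbation $v=(v_1,v_2)$ of $u$ we introduce, as in \cite{La05}, the unknowns $\zeta:=v_1$ and $\theta:=v_2-Bv_1$. By (W1), the linearisation of the first equation of \eqref{ww} is $\partial_t\zeta=G\theta-\dv(V\zeta)$. That of the second is $D_tv_2=-\zeta+BD_t\zeta$. Allowing for sources, we thus consider
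\begin{equation}
\label{linear}
\partial_t\zeta+\dv(V\zeta)-G\theta=r_1\;,\qquad D_t\theta+\ta\zeta=r_2\;.
\end{equation}
The \emph{energy} of $(\zeta,\theta)$ at time $t$ is
\begin{equation*}
E_t(\zeta,\theta):=\int\big(\ta|\zeta|^2+\bar\theta\,G\theta\big)\;,
\end{equation*}
and we set $\en{(\zeta,\theta)}:=\|\zeta\|_{L^2}+\|\theta\|_{H^{1/2}}$.

\begin{lemma}
\label{energy}
Smooth solutions of \eqref{linear} satisfy, for $0\le t\le T$,
\begin{equation*}
\en{(\zeta,\theta)(t)}\le C\,\en{(\zeta,\theta)(0)}+C\int_0^t\en{(r_1,r_2)(t')}\,dt'\;.
\end{equation*}
\end{lemma}

\begin{proof}
By (W2) and G\aa rding's inequality, $E_t+\|\theta\|_{L^2}^2$ is equivalent to $\en{(\zeta,\theta)}^2$. When we differentiate it in time, the two terms $\pm2\Real\int\ta\bar\zeta\,G\theta$ cancel. The transport term for $\zeta$ is bounded by $C\|\zeta\|_{L^2}^2$ after an integration by parts. Moreover,
\begin{equation*}
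2\Real\int\overline{G\theta}\;V\cdot\nabla\theta=\int\bar\theta\,\big([G,V\cdot\nabla]-(\dv V)G\big)\theta\;.
\end{equation*}
The operator on the right has order one, and so does $\partial_tG$. Their contributions are therefore bounded by $C\|\theta\|_{H^{1/2}}^2$. The remaining terms are estimated directly, and Gronwall's inequality gives the claim.
\end{proof}

\subsection{The construction of beams and the characterisation of their energy}
\label{construction}

\begin{definition}
A \emph{ray} is a solution $(x(t),\xi(t))$, with $\xi\ne0$, of
\begin{equation*}
\dot x=V(t,x)\;,\qquad\dot\xi=-DV(t,x)^T\xi\;.
\end{equation*}
Its \emph{intrinsic frequency} is $\sqrt{\ta\,\ell}$, evaluated at $(t,x(t),\xi(t))$.
\end{definition}

Fix a ray with initial point $(x_0,\xi_0)$, where $|\xi_0|=1$. Let $U$ be a small disc around $x_0$, and let $\Phi_t$ be the flow of $V$. On the tube $\{(t,\Phi_t(x')):x'\in U\}$ we define real functions $\phi$, $\Omega$ and $\chi$ by
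\begin{equation*}
\phi\big(t,\Phi_t(x')\big)=\xi_0\cdot(x'-x_0)\;,\qquad\Omega=\sqrt{\ta\,\ell(t,x,\nabla\phi)}\;,\qquad D_t\chi=\Omega\;,\quad\chi|_{t=0}=0\;.
\end{equation*}
Then $D_t\phi=0$, and $\nabla\phi=(D\Phi_t)^{-T}\xi_0$ does not vanish. In particular $\nabla\phi(t,x(t))=\xi(t)$. Since the equation for $\phi$ is linear, no caustics form. In contrast to \cite{Sb}, a real phase is therefore sufficient.

Given a real function $f_0\in C_c^\infty(U)$, let $f$ solve the transport equation
\begin{equation}
\label{transport}
\frac{2\Omega}{\ta}D_tf+f\,(D_t+\dv V)\frac{\Omega}{\ta}=i\big(\partial_\xi\ell(t,x,\nabla\phi)\cdot\nabla\chi\big)f\;,\qquad f|_{t=0}=f_0\;.
\end{equation}
It is supported in the tube, and we extend it by zero. The two \emph{beams} with parameter $\lambda\ge1$ are
\begin{equation*}
\theta_\pm:=\lambda^{-\frac12}fe^{i\Theta_\pm}\;,\qquad\zeta_\pm:=-\ta^{-1}D_t\theta_\pm\;,\qquad\text{where }\ \Theta_\pm:=\lambda\phi\mp\lambda^{\frac12}\chi\;.
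\end{equation*}
We call $\A:=\Omega|f|^2/\ta$ their \emph{action density}.

\begin{theorem}
\label{beam}
The following holds uniformly for $0\le t\le T$ as $\lambda\to\infty$.
\begin{enumerate}[(i)]
\item The beams solve \eqref{linear} with $r_2=0$ and $\|r_1\|_{L^2}=\bigO(\lambda^{-1/2})$.
\item We have $\zeta_\pm=\pm i(\Omega/\ta)fe^{i\Theta_\pm}+\bigO(\lambda^{-1/2})$ in $L^2$.
\item The integral $\int\A$ does not depend on $t$, and
\begin{equation*}
E_t(\zeta_\pm,\theta_\pm)=2\int\Omega\,\A+\bigO(\lambda^{-\frac12})\;.
\end{equation*}
\end{enumerate}
\end{theorem}

If we normalise $2\int\A=1$, and take first $U$ small and then $\lambda$ large, (iii) becomes \eqref{slogan}.

\begin{proof}
Put $\mu:=\lambda^{1/2}$. Since $D_t\Theta_\pm=\mp\mu\Omega$, we have
\begin{equation*}
D_t(fe^{i\Theta_\pm})=(\mp i\mu\Omega f+D_tf)e^{i\Theta_\pm}\;.
\end{equation*}
This gives (ii). Differentiating once more, we find
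\begin{equation*}
(D_t+\dv V)\,\ta^{-1}D_t(fe^{i\Theta_\pm})=e^{i\Theta_\pm}\Big(-\mu^2\frac{\Omega^2}{\ta}f\mp i\mu\Big[\frac{2\Omega}{\ta}D_tf+f(D_t+\dv V)\frac\Omega\ta\Big]+\bigO(1)\Big)\;.
\end{equation*}
The phases $\phi\mp\mu^{-1}\chi$ form a bounded family in $C^\infty$, and for large $\mu$ their gradients are bounded away from zero on the support of $f$. The standard expansion for a pseudodifferential operator acting on an oscillatory function \cite[Chapter VIII]{Ta} therefore applies uniformly. It gives
\begin{equation}
\label{Gexp}
\begin{split}
G(fe^{i\Theta_\pm})&=\mu^2\,\ell(t,x,\nabla\phi\mp\mu^{-1}\nabla\chi)\,fe^{i\Theta_\pm}+\bigO(1)\\
&=\big(\mu^2\ell\mp\mu\,\partial_\xi\ell\cdot\nabla\chi\big)fe^{i\Theta_\pm}+\bigO(1)
\end{split}
\end{equation}
in $L^2$, where in the last line $\ell$ and $\partial_\xi\ell$ are evaluated at $\nabla\phi$. We add the two expansions. The terms of order $\mu^2$ cancel because $\Omega^2=\ta\ell$, and those of order $\mu$ cancel by \eqref{transport}. Since
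\begin{equation*}
r_1=-\big[(D_t+\dv V)\,\ta^{-1}D_t+G\big]\theta_\pm\;,
\end{equation*}
this proves (i).

Next we multiply \eqref{transport} by $\bar f$ and take the real part. The result is the conservation law
\begin{equation*}
\partial_t\A+\dv(V\A)=0\;,
\end{equation*}
so $\int\A$ is constant. Finally, (ii) and \eqref{Gexp} give
\begin{equation*}
E_t=\int\Big(\frac{\Omega^2}{\ta}+\ell\Big)|f|^2+\bigO(\mu^{-1})=2\int\Omega\,\A+\bigO(\mu^{-1})\;.\qedhere
\end{equation*}
\end{proof}

\subsection{A general amplification theorem for the nonlinear system}
\label{nonlinear}

The next theorem turns the blue-shift of a single ray into growth for the nonlinear system. It is formulated so that no estimate for the perturbed solutions has to be proved: their boundedness is the hypothesis that will be contradicted in Part II.

\begin{theorem}
\label{amplify}
Let $s\ge4\sigma$, $\delta>0$ and $\kappa\ge2$. Assume that $u$ has a ray with $|\xi(0)|=1$ and $|\xi(T)|>\kappa$. Then there are smooth real functions $p_\lambda$, with $\|p_\lambda\|_{s+1/2}\le\delta$ for large $\lambda$, which have the following property.

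Suppose that for all large $\lambda$ the solution $u^\lambda=(\eta^\lambda,\psi^\lambda)$ of \eqref{ww} with data $u(0)+(0,p_\lambda)$ exists on $[0,T]$ and satisfies $\|u^\lambda(t)\|_\sigma\le c_*$. Suppose also that $\|u^\lambda(t)\|_s$ is bounded uniformly in $t$ and $\lambda$. Then
\begin{equation*}
\limsup_{\lambda\to\infty}\|\eta^\lambda(T)\|_s\ge\tfrac13\,\kappa^s\delta\;.
\end{equation*}
\end{theorem}

\begin{proof}
Choose $U$ so small that $|\nabla\phi(T,\cdot)|\ge\kappa'$ on $\Phi_T(U)$ for some $\kappa'>\kappa$. Choose $f_0$ with $\|f_0\|_{L^2}=\delta$, and set
\begin{equation*}
p_\lambda:=\lambda^{-s-\frac12}f_0\cos\big(\lambda\,\xi_0\cdot(x-x_0)\big)\;.
\end{equation*}
Then $\|p_\lambda\|_{s+1/2}\to\delta/\sqrt2$ as $\lambda\to\infty$.

We compare the perturbation with the real superposition
\begin{equation*}
(\tilde\zeta,\tilde\theta):=\tfrac12\Real\big[(\zeta_+,\theta_+)+(\zeta_-,\theta_-)\big]\;.
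\end{equation*}
With $g:=\Omega f/\ta$, Theorem \ref{beam} (ii) gives
\begin{equation}
\label{standing}
\tilde\zeta=\Real\big(ge^{i\lambda\phi}\big)\sin\big(\lambda^{\frac12}\chi\big)+\bigO(\lambda^{-\frac12})\quad\text{in }L^2\;.
\end{equation}
In particular $\|\tilde\zeta(0)\|_{L^2}=\bigO(\lambda^{-1/2})$. Also $\tilde\theta(0)=\lambda^sp_\lambda$.

Let $v:=u^\lambda-u$, and let $(\zeta,\theta)$ be the corresponding unknowns of Section \ref{lin}. By Taylor's formula for $X$ on the ball $\|\cdot\|_\sigma\le c_*$, they solve \eqref{linear} with $\en{(r_1,r_2)}\le C\|v\|_\sigma^2$. Since $\|v\|_{4\sigma}\le\|v\|_s\le C$, interpolation yields
\begin{equation*}
\en{(r_1,r_2)}\le C\|v\|_0^{\frac32}\|v\|_{4\sigma}^{\frac12}\le C\en{(\zeta,\theta)}^{\frac32}\;.
\end{equation*}
Initially $\en{(\zeta,\theta)}\le C\lambda^{-s}$. By Lemma \ref{energy} and a continuity argument, this bound persists on $[0,T]$ for large $\lambda$, with a larger constant. Hence $\en{(r_1,r_2)}\le C\lambda^{-3s/2}$. We now apply Lemma \ref{energy} to the difference $\lambda^s(\zeta,\theta)-(\tilde\zeta,\tilde\theta)$ and use Theorem \ref{beam} (i). This gives
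\begin{equation}
\label{close}
\big\|\lambda^s\big(\eta^\lambda-\eta\big)(T)-\tilde\zeta(T)\big\|_{L^2}\le C\lambda^{-\frac12}+C\lambda^{-\frac s2}\longrightarrow0\;.
\end{equation}

It remains to estimate $\tilde\zeta(T)$ from below. By \eqref{standing} and non-stationary phase,
\begin{equation*}
\|\tilde\zeta(T)\|_{L^2}^2=\frac12\int|g|^2\sin^2\big(\lambda^{\frac12}\chi\big)\Big|_{t=T}+o(1)\;.
\end{equation*}
We have $\chi(T,\cdot)>0$ on the support of $g(T,\cdot)$. The average of the right hand side over $\lambda^{1/2}\in[1,R]$ therefore tends to $\frac14\int|g(T)|^2$ as $R\to\infty$. Now $|g|^2=(\Omega/\ta)\A$, and $\Omega/\ta=\sqrt{\ell/\ta}\ge\sqrt{|\nabla\phi|/2}$. This lower bound is at least $1$ at time $T$ and equals $1/\sqrt2$ at time $0$. By the conservation of $\int\A$,
\begin{equation*}
\limsup_{\lambda\to\infty}\|\tilde\zeta(T)\|_{L^2}^2\ge\frac14\int\A(T)=\frac14\int\A(0)\ge\frac{\delta^2}{4\sqrt2}\ge\frac{\delta^2}9\;.
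\end{equation*}

Let $P_\lambda$ be the projection onto the frequencies $|k|>\kappa\lambda$. For $|k|\le\kappa\lambda$ and large $\lambda$, the phases $\Theta_\pm(T,x)\pm k\cdot x$, with any choice of signs, have gradient at least $c\lambda$ on $\Phi_T(U)$. So $\|(1-P_\lambda)\tilde\zeta(T)\|_{L^2}\to0$. Since $\eta(T)$ is smooth, also $\lambda^s\|P_\lambda\eta(T)\|_{L^2}\to0$. Together with \eqref{close}, this gives
\begin{equation*}
\|\eta^\lambda(T)\|_s\ge(\kappa\lambda)^s\|P_\lambda\eta^\lambda(T)\|_{L^2}\ge\kappa^s\|\tilde\zeta(T)\|_{L^2}-o(1)\;,
\end{equation*}
which proves the theorem.
\end{proof}

\section{Part II: Applications to the growth of Sobolev norms}

In this part $\Gamma$ is generated by two unit vectors $k_1,k_2$ with
\begin{equation}
\label{angle}
|k_1\cdot k_2|<\tfrac12\tanh^2h\;.
\end{equation}
The square lattice satisfies this for every depth. Since $|k_1\cdot k_2|<\frac12$, the shortest non-zero vectors of $\Gamma$ are exactly $\pm k_1$ and $\pm k_2$. We prove the following quantitative result, from which Theorem \ref{main} follows by scaling.

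\begin{theorem}
\label{precise}
Assume \eqref{angle}. There are constants $s_0,c,C>0$, depending only on $\Gamma$ and $h$, with the following property. Let $s\ge s_0$, $\eps>0$ and $2\le\rho\le\eps^{-c}$. Then there is a smooth solution of \eqref{ww} on an interval $[0,T]$, with $T\le C\eps^{-2}\log\rho$, such that
\begin{equation*}
\|u(0)\|_{s+\frac12}\le\eps\;,\qquad\|u(T)\|_s=\rho^s\eps\;,
\end{equation*}
and $\|u(t)\|_r\le C\rho^r\eps$ for all $0\le t\le T$ and $0\le r\le s$.
\end{theorem}

We take $s_0=4\sigma$. From now on constants depend only on $\Gamma$ and $h$, unless stated otherwise. We write
\begin{equation*}
Y=\bigO_\rho(\eps^j)\qquad\text{if}\qquad|Y|\le\rho^C\eps^j
\end{equation*}
for some such constant $C$. As $\rho\ge2$, constant factors and factors of $\log\rho$ can be absorbed in this notation. As $\eps\le\rho^{-1/c}$, any given quantity that is $\bigO_\rho(\eps^{1/4})$ can be made as small as we wish by decreasing $c$. We do this finitely many times.

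\subsection{The low norms}
\label{apriori}

For $k\in\Gamma\setminus0$ let
\begin{equation*}
z_k:=\tfrac1{\sqrt2}\big(\omega_k^{-1/2}\hat\eta_k+i\,\omega_k^{1/2}\hat\psi_k\big)\;.
\end{equation*}
The quadratic part of the energy, and the total wave action, are
\begin{equation*}
H_2:=\frac12\int\big(\eta^2+\psi\,G_0\psi\big)=\sum_k\omega_k|z_k|^2\;,\qquad N:=\sum_k|z_k|^2\;.
\end{equation*}
Since $\omega^2\le\omega_k^2\le|k|$ and $\omega\le1$, and by (W1), we have on the ball $\|u\|_\sigma\le c_*$
\begin{equation}
\label{H2}
\tfrac12\omega^2\|u\|_0^2\le H_2(u)\le\tfrac12\|u\|_{1/2}^2\;,\qquad|H(u)-H_2(u)|\le C\|u\|_\sigma^3\;.
\end{equation}

\begin{lemma}
\label{low}
Let $u$ be a smooth solution on $[0,t_1]$ with $\|u(0)\|_{s+1/2}\le\eps$ and $\|u(t)\|_s\le\rho^s\eps$. If $c$ is small enough, then on $[0,t_1]$
\begin{equation*}
\|u(t)\|_r\le2\omega^{-1}\rho^r\eps\quad\text{for }0\le r\le s\;,\qquad\|u(t)\|_\sigma\le\tfrac12c_*\;.
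\end{equation*}
\end{lemma}

\begin{proof}
As long as $\|u(t)\|_0\le2\eps/\omega$, the first bound follows by interpolation. In particular $\|u(t)\|_\sigma=\bigO_\rho(\eps)$, which gives the second bound. By \eqref{H2} and the conservation of $H$ we then have
\begin{equation*}
\|u(t)\|_0^2\le2\omega^{-2}\big(\tfrac12\eps^2+\bigO_\rho(\eps^3)\big)\le2\omega^{-2}\eps^2\;.
\end{equation*}
This improves the assumption, and the lemma follows by continuity.
\end{proof}

\subsection{The persistence of the pump}
\label{persist}

The \emph{pump} is the solution of \eqref{ww} with data
\begin{equation}
\label{pump}
\eta(0)=A\cos(k_1\cdot x)\;,\qquad\psi(0)=-\frac A\omega\cos(k_2\cdot x)\;,\qquad A:=\frac{\omega\eps}2\;.
\end{equation}
These data satisfy $\|u(0)\|_{s+1/2}\le\eps/2$. By uniqueness, the pump is even in $x$.

Let $\Pi$ be the projection onto the four modes $\pm k_1,\pm k_2$, and let $u^\perp:=u-\Pi u$. For any $u$, we denote by $a_j$ and $b_j$ the coefficients of $\cos(k_j\cdot x)$ in $\eta$ and $\psi$, and we set
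\begin{equation*}
\alpha_j:=a_j+i\omega b_j=\sqrt{2\omega}\,(z_{k_j}+z_{-k_j})\;,\qquad w_\pm:=\tfrac12(\alpha_1\pm i\alpha_2)\;,\qquad L:=a_1b_2-a_2b_1\;.
\end{equation*}
If $u$ is even, then $\Pi u$ is determined by $w_+$ and $w_-$, and
\begin{equation}
\label{wpm}
H_2(\Pi u)=\tfrac12\big(|w_+|^2+|w_-|^2\big)\;,\qquad-\omega L=|w_+|^2-|w_-|^2\;.
\end{equation}
For the data \eqref{pump} we have $w_+=A$, $w_-=0$ and $u^\perp=0$.

Define
\begin{equation}
\label{Tstar}
\nu:=\sqrt{\big(1-(k_1\cdot k_2)^2\big)\big(\omega^4-\omega^{-4}(k_1\cdot k_2)^2\big)}\;,\qquad T_*:=\frac{2\omega}{\nu A^2}\log(4\rho)\;.
\end{equation}
By \eqref{angle}, $\nu$ is real and positive. Thus $T_*\le C\eps^{-2}\log\rho$.

We need one result from normal form theory, which is proved in the appendix. The Poisson bracket is
\begin{equation*}
\{P,Q\}:=-i\sum_k\big(\partial_{z_k}P\,\partial_{\bar z_k}Q-\partial_{\bar z_k}P\,\partial_{z_k}Q\big)\;,
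\end{equation*}
so that $\frac d{dt}P=\{P,H\}$. A polynomial in $(z,\bar z)$ is called \emph{balanced} if each of its monomials contains as many factors $z$ as factors $\bar z$.

\begin{lemma}
\label{nf}
There are an integer $\sigma\ge6$ and a balanced homogeneous polynomial $Z$ of degree four, invariant under the isometries of the torus, such that the following holds for $Q=N$ and for $Q=|w_-|^2$. The polynomial $\{Q,Z\}$ is given by a four-linear form that is bounded with respect to $\|\cdot\|_\sigma$. Moreover, there is a real polynomial $\tilde Q$ such that
\begin{equation*}
|\tilde Q(u)-Q(u)|\le C\|u\|_\sigma^3\;,\qquad\Big|\frac d{dt}\tilde Q(u)-\{Q,Z\}(u)\Big|\le C\|u\|_\sigma^5
\end{equation*}
along every smooth solution with $\|u\|_\sigma\le c_*$.
\end{lemma}

\begin{proposition}
\label{persistence}
Suppose that the pump exists on $[0,T_*]$ and satisfies $\|u(t)\|_s\le\rho^s\eps$ there. Then, on $[0,T_*]$,
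\begin{equation*}
\|u\|_\sigma=\bigO_\rho(\eps)\;,\qquad\|u^\perp\|_\sigma=\bigO_\rho(\eps^{\frac54})\;,\qquad L=-\frac{A^2}\omega+\bigO_\rho(\eps^{\frac94})\;.
\end{equation*}
\end{proposition}

\begin{proof}
Lemma \ref{low} gives $\|u\|_{2\sigma}=\bigO_\rho(\eps)$, and hence the first claim.

\emph{The higher modes.} By \eqref{H2} and the conservation of $H$, the quantity $H_2$ changes by $\bigO_\rho(\eps^3)$. Since $Z$ is balanced, $\{N,Z\}=0$. By Lemma \ref{nf}, $N$ therefore changes by $\bigO_\rho(\eps^3)+T_*\,\bigO_\rho(\eps^5)=\bigO_\rho(\eps^3)$. Now
\begin{equation*}
H_2-\omega N=\sum_{|k|>1}(\omega_k-\omega)|z_k|^2
\end{equation*}
vanishes initially, and it is bounded below by a positive multiple of $H_2(u^\perp)$. Hence
\begin{equation}
\label{perp}
H_2(u^\perp)=\bigO_\rho(\eps^3)\;.
\end{equation}
So $\|u^\perp\|_0=\bigO_\rho(\eps^{3/2})$. Interpolation with $\|u^\perp\|_{2\sigma}=\bigO_\rho(\eps)$ gives the second claim. From \eqref{wpm} and \eqref{perp} we also obtain
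\begin{equation}
\label{sum}
|w_+|^2+|w_-|^2=A^2+\bigO_\rho(\eps^3)\;.
\end{equation}

\emph{The mode $w_-$.} Let $P:=\{|w_-|^2,Z\}$. This is a balanced polynomial of degree four. We claim that for even $u$
\begin{equation}
\label{P}
|P(\Pi u)|\le C\big(|w_+|^2+|w_-|^2\big)|w_-|^2\;.
\end{equation}
Let $\iota$ be the isometry of the torus defined by
\begin{equation*}
k_1\cdot\iota(x)=k_2\cdot x\;,\qquad k_2\cdot\iota(x)=k_1\cdot x+\pi\;.
\end{equation*}
It is a reflection followed by a translation. The map $u\mapsto u\circ\iota$ sends $(\alpha_1,\alpha_2)$ to $(-\alpha_2,\alpha_1)$, and hence $w_\pm$ to $\pm iw_\pm$. It preserves $|w_-|^2$, $Z$ and the bracket, so it preserves $P$.

For even $u$, the function $P(\Pi u)$ is a balanced polynomial in $w_\pm$ and $\bar w_\pm$. A balanced monomial of total degree $n$ in $(w_-,\bar w_-)$ is multiplied by $(-1)^n$ under the above map. Thus only even $n$ occur. The value $n=0$ does not occur either, because the differential of $|w_-|^2$, and with it $P$, vanishes where $w_-=0$. This proves \eqref{P}.

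By Lemma \ref{nf} we have
\begin{equation*}
|P(u)-P(\Pi u)|\le C\|u\|_\sigma^3\|u^\perp\|_\sigma=\bigO_\rho(\eps^{\frac{17}4})\;.
\end{equation*}
By \eqref{sum}, $|w_+|^2+|w_-|^2\le\eps^2$. We integrate the second estimate of Lemma \ref{nf} for $Q=|w_-|^2$ and use $w_-(0)=0$. The result is
\begin{equation*}
|w_-(t)|^2\le\bigO_\rho(\eps^{\frac94})+C\eps^2\int_0^t|w_-(t')|^2\,dt'\;.
\end{equation*}
The constant in front of the integral does not depend on $\rho$, so $e^{C\eps^2T_*}$ is bounded by a fixed power of $\rho$. Gronwall's inequality gives $|w_-|^2=\bigO_\rho(\eps^{9/4})$. The third claim now follows from \eqref{wpm} and \eqref{sum}.
\end{proof}

\subsection{The blue-shift at the stagnation point}
\label{blue}

Since the pump is even, $V$ is odd, and so $V(t,0)=0$ for all $t$. The rays that start at the origin therefore stay there. They are given by $\xi(t)=F(t)^{-T}\xi(0)$, where
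\begin{equation*}
\dot F=DV(t,0)\,F\;,\qquad F(0)=I\;.
\end{equation*}

\begin{proposition}
\label{blueshift}
Under the assumptions of Proposition \ref{persistence}, and if $c$ is small enough, the pump has a ray with $|\xi(0)|=1$ and $|\xi(T_*)|\ge3\rho$.
\end{proposition}

\begin{proof}
We first write $V$ as a time derivative plus a drift. Then we average the equation for $F$.

\emph{The drift.} In this step all errors are measured in $C^1$. We let $G_0^{-1}$ act as zero on constants. By (W1),
\begin{equation*}
\partial_t\eta=G_0\psi-G_0(\eta G_0\psi)-\dv(\eta\nabla\psi)+\bigO_\rho(\eps^3)\;,\qquad V=\nabla\psi-(G_0\psi)\nabla\eta+\bigO_\rho(\eps^3)\;,
\end{equation*}
and these errors are in fact bounded in $H^{\sigma-1}$. We apply $\nabla G_0^{-1}$ to the first identity and eliminate $\nabla\psi$ from the second. This gives
\begin{equation*}
V=\partial_t\nabla G_0^{-1}\eta+\eta\nabla G_0\psi+\nabla G_0^{-1}\dv(\eta\nabla\psi)+\bigO_\rho(\eps^3)\;.
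\end{equation*}
By Proposition \ref{persistence} we may replace $u$ by $\Pi u=:(\eta_1,\psi_1)$ in the two quadratic terms, at the cost of an error $\bigO_\rho(\eps^{9/4})$. We have $G_0\psi_1=\omega^2\psi_1$ and
\begin{equation*}
\eta_1\nabla\psi_1=\tfrac12\nabla(\eta_1\psi_1)+\tfrac12W\;,\qquad W:=\eta_1\nabla\psi_1-\psi_1\nabla\eta_1\;.
\end{equation*}
The field $W$ is divergence free, because $\Delta\eta_1=-\eta_1$ and $\Delta\psi_1=-\psi_1$. Moreover $\partial_t\eta_1=\omega^2\psi_1+\bigO_\rho(\eps^2)$, so that $\eta_1\psi_1=\frac1{2\omega^2}\partial_t(\eta_1^2)+\bigO_\rho(\eps^3)$. We conclude that
\begin{equation}
\label{drift}
V=\partial_t\nabla q+\frac{\omega^2}2W+\bigO_\rho(\eps^{\frac94})\;,\qquad q:=G_0^{-1}\eta+\frac1{4\omega^2}\big(\omega^2+G_0^{-1}\Delta\big)(\eta_1^2)\;.
\end{equation}

Let $K_j:=k_jk_j^T$. Explicitly,
\begin{equation*}
W=L\,\big(\cos(k_1\cdot x)\,\nabla\cos(k_2\cdot x)-\cos(k_2\cdot x)\,\nabla\cos(k_1\cdot x)\big)\;,
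\end{equation*}
and hence $DW(t,0)=L\,(K_1-K_2)$. With $Y(t):=\nabla^2q(t,0)$, the identity \eqref{drift} gives
\begin{equation}
\label{DV}
DV(t,0)=\dot Y+\frac{\omega^2}2L\,(K_1-K_2)+\bigO_\rho(\eps^{\frac94})\;.
\end{equation}

\emph{Averaging.} By Proposition \ref{persistence} and the equation for $\eta$,
\begin{equation*}
Y=-\omega^{-2}(a_1K_1+a_2K_2)+\bigO_\rho(\eps^{\frac54})\;,\qquad\dot Y=-(b_1K_1+b_2K_2)+\bigO_\rho(\eps^{\frac54})\;.
\end{equation*}
In particular $Y$ and $\dot Y$ are $\bigO_\rho(\eps)$, and
\begin{equation}
\label{comm}
[\dot Y,Y]=-\omega^{-2}L\,[K_1,K_2]+\bigO_\rho(\eps^{\frac94})\;.
\end{equation}
Set $R:=F^{-1}e^Y$. Then
\begin{equation*}
\dot R=R\,\big(e^{-Y}\partial_te^Y-e^{-Y}DV(t,0)\,e^Y\big)\;.
\end{equation*}
We have
\begin{equation*}
e^{-Y}\partial_te^Y=\dot Y+\tfrac12[\dot Y,Y]+\bigO_\rho(\eps^3)\;,\qquad e^{-Y}\dot Ye^Y=\dot Y+[\dot Y,Y]+\bigO_\rho(\eps^3)\;.
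\end{equation*}
Inserting \eqref{DV}, \eqref{comm} and the value of $L$ from Proposition \ref{persistence}, we obtain
\begin{equation}
\label{R}
\dot R=R\,\Big(\frac{A^2}{2\omega}J+\bigO_\rho(\eps^{\frac94})\Big)\;,\qquad J:=\omega^2(K_1-K_2)-\omega^{-2}[K_1,K_2]\;.
\end{equation}
In coordinates in which $k_{1,2}=(\cos\frac\beta2,\pm\sin\frac\beta2)$, we compute
\begin{equation*}
J=\sin\beta\begin{pmatrix}0&\omega^2+\omega^{-2}\cos\beta\\ \omega^2-\omega^{-2}\cos\beta&0\end{pmatrix}\;.
\end{equation*}
Its eigenvalues are $\pm\nu$, with $\nu$ as in \eqref{Tstar}.

For small $c$, the matrix in parentheses in \eqref{R} has norm at most $C\eps^2$. The Gronwall factor on $[0,T_*]$ is therefore a fixed power of $\rho$. Since $e^{\pm Y}=I+\bigO_\rho(\eps)$, Duhamel's formula gives
\begin{equation*}
F(T_*)^{-1}=\exp\Big(\frac{A^2T_*}{2\omega}J\Big)+\bigO_\rho(\eps^{\frac14})\;.
\end{equation*}
By the choice of $T_*$, the exponential has the eigenvalue $4\rho$. Hence $F(T_*)^{-T}$ has norm at least $3\rho$ when $c$ is small. It remains to take for $\xi(0)$ a unit vector on which this norm is attained.
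\end{proof}

\subsection{The proof of the growth theorems}
\label{conclusion}

\begin{proof}[Proof of Theorem \ref{precise}]
We claim that some smooth solution with $\|u(0)\|_{s+1/2}\le\eps$ reaches $\|u(t)\|_s=\rho^s\eps$ at a time $t\le T_*$. If $T$ is the first such time, then Lemma \ref{low} gives the remaining bounds of the theorem.

Suppose that the claim is false. Then every smooth solution with $\|u(0)\|_{s+1/2}\le\eps$ satisfies $\|u(t)\|_s<\rho^s\eps$ for all $t\le T_*$ in its interval of existence. By Lemma \ref{low} and (W3), every such solution exists on $[0,T_*]$ and satisfies
\begin{equation}
\label{hyp}
\|u(t)\|_\sigma\le c_*\;,\qquad\|u(t)\|_s<\rho^s\eps\qquad\text{for }0\le t\le T_*\;.
\end{equation}
This applies in particular to the pump. By Proposition \ref{blueshift}, the pump has a ray with $|\xi(0)|=1$ and $|\xi(T_*)|\ge3\rho$.

We now keep $\eps$ and $\rho$ fixed and apply Theorem \ref{amplify} to the pump on $[0,T_*]$, with $\kappa=2\rho$ and $\delta=\eps/2$. For large $\lambda$ we have $\|u^\lambda(0)\|_{s+1/2}\le\eps$. So the solutions $u^\lambda$ satisfy \eqref{hyp} too, and the hypotheses of that theorem hold. It gives
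\begin{equation*}
\limsup_{\lambda\to\infty}\|\eta^\lambda(T_*)\|_s\ge\frac{2^s}6\,\rho^s\eps>\rho^s\eps\;,
\end{equation*}
which contradicts \eqref{hyp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Gamma=d_1\Z\times d_2\Z$. For positive integers $m,n$, the two vectors $(md_1,\pm nd_2)$ belong to $\Gamma$ and have the same length $d\ge d_1$. We choose $m/n$ so close to $d_2/d_1$ that the cosine of the angle between them is smaller in modulus than $\frac12\tanh^2(d_1h)$. The unit vectors $k_{1,2}:=d^{-1}(md_1,\pm nd_2)$ then satisfy \eqref{angle} for the depth $dh$.

Let $(\eta,\psi)$ solve \eqref{ww} at depth $dh$, with wave vectors in $\Z k_1+\Z k_2$. Then
\begin{equation*}
\big(d^{-1}\eta(d^{\frac12}t,dx),\ d^{-\frac32}\psi(d^{\frac12}t,dx)\big)
\end{equation*}
solves \eqref{ww} at depth $h$, with wave vectors in $\Gamma$. This transformation changes each of the norms $\|\cdot\|_r$, $0\le r\le s+\frac12$, by at most a factor $C_s\ge1$ in either direction.

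Increase $s_0$ so that $s_0\ge2/c$. We apply Theorem \ref{precise} with $\eps':=\eps/C_s$ in place of $\eps$, and with $\rho:=(\eps')^{-2/s}$. For small $\eps$ we have $2\le\rho\le(\eps')^{-c}$. The resulting solution satisfies
\begin{equation*}
\|u(0)\|_{s+\frac12}\le\eps'\;,\qquad\|u(T)\|_s=1/\eps'\;,\qquad\|u(t)\|_{s/4}\le C(\eps')^{\frac12}\;,
\end{equation*}
with $T\le C(\eps')^{-2}|\log\eps'|$. After rescaling, it has all the properties claimed.
\end{proof}

\subsection{The scope of the argument}
\label{open}

The proof shows that the growing solution is either the pump \eqref{pump} itself or the pump with one beam added. It does not decide between the two. Since derivative losses are absorbed by interpolation, it requires $s$ to be large.

Two questions remain open. The first is whether there is an orbit that is unbounded as $t\to\infty$; we control the pump only for a finite time. The second is whether Theorem \ref{main} holds for irrotational two-dimensional fluids. Our drift \eqref{drift} comes from two linearly independent wave vectors of the same length, and such a pair does not exist when $x$ is one-dimensional.

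\appendix

\section{The normal form}

We prove Lemma \ref{nf}. The argument is the usual formal Birkhoff normal form, which for water waves goes back to \cite{Zak}. We apply it only to the functions $Q$ and never to the solution, so no change of variables has to be inverted.

Write $z_k^+=z_k$ and $z_k^-=\bar z_k$. By a \emph{form of degree $n\ge2$} we mean an expression
\begin{equation*}
P=\sum c^{\varsigma_1\dots\varsigma_n}_{l_1\dots l_n}\,z_{l_1}^{\varsigma_1}\cdots z_{l_n}^{\varsigma_n}\;,\qquad l_j\in\Gamma\setminus0\;,\quad\varsigma_j=\pm\;,
\end{equation*}
with the following two properties, for some constants $C$ and $m$. The coefficients are bounded by $C\prod_j|l_j|^m$, and they vanish unless $|\sum_j\varsigma_jl_j|\le C$.

We record three facts.
\begin{itemize}
\item Since $\sum_k|k|^m|z_k|\le C\|u\|_{m+2}$, the multilinear form associated with $P$ is bounded with respect to $\|\cdot\|_{m+2}$.
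\item The bracket of forms of degrees $n$ and $n'$ is a form of degree $n+n'-2$. Indeed, when the other indices are fixed, the contracted index ranges over boundedly many values, and its length is at most a constant times the product of their lengths.
\item The polynomials $H_2$, $N$ and $|w_-|^2$ are forms. By (W1), so are the Taylor coefficients $H_3$ and $H_4$ of $H$. Translation invariance shows that the monomials of $H_3$ and $H_4$ satisfy $\sum_j\varsigma_jl_j=0$.
\end{itemize}

\emph{Non-resonance.} Write $\omega(r)=\sqrt{r\tanh(hr)}$. This function is increasing, and $\omega(r)/r$ is strictly decreasing. For $r\ge r'\ge1$ it follows that
\begin{equation*}
\omega(r)+\omega(r')-\omega(r+r')\ge r'\Big(\frac{\omega(r')}{r'}-\frac{\omega(r+r')}{r+r'}\Big)\ge\omega(r')-\tfrac12\omega(2r')\ge c_0>0\;.
\end{equation*}
The last bound holds because $\omega(r')-\frac12\omega(2r')$ is continuous, positive, and tends to infinity with $r'$.

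Consider a monomial of degree three or four with $\sum_j\varsigma_jl_j=0$ that is not balanced. Either all its signs agree, or exactly one differs from the others. In the second case one wave vector is the sum of the others. In both cases we therefore have
\begin{equation*}
\Big|\sum_j\varsigma_j\omega_{l_j}\Big|\ge\min(c_0,\omega)\;.
\end{equation*}
Taking the bracket of a monomial with $H_2$ multiplies it by $-i\sum_j\varsigma_j\omega_{l_j}$. Hence we can solve, monomial by monomial,
\begin{equation*}
\{H_2,S_3\}=-H_3\;,\qquad\{H_2,S_4\}=Z-H_4-\tfrac12\{H_3,S_3\}\;,
\end{equation*}
where $Z$ is defined as the balanced part of $H_4+\frac12\{H_3,S_3\}$, and $S_4$ is chosen without balanced part. This defines real forms $S_3$, $S_4$ and $Z$. They are invariant under the isometries of the torus, because these preserve $H_2$, $H_3$, $H_4$, the bracket and the notion of a balanced polynomial.

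\emph{The modified functions.} Let $\mathcal T:=\exp\{\,\cdot\,,S_3+S_4\}$ act on formal series of forms. It is invertible, it preserves the bracket, and it does not change the term of lowest degree. With $H^{\le4}:=H_2+H_3+H_4$, the two equations above say that
\begin{equation*}
\mathcal TH^{\le4}=H_2+Z+(\text{terms of degree}\ge5)\;.
\end{equation*}
For $Q=N$ and for $Q=|w_-|^2$ we have $\{Q,H_2\}=0$. Consequently,
\begin{equation*}
\{\mathcal T^{-1}Q,H^{\le4}\}=\mathcal T^{-1}\{Q,\mathcal TH^{\le4}\}=\{Q,Z\}+(\text{terms of degree}\ge5)\;.
\end{equation*}
Let $\tilde Q$ be the part of $\mathcal T^{-1}Q$ of degree at most four. Then $\tilde Q-Q$ is a sum of forms of degrees three and four, and $\{\tilde Q,H^{\le4}\}-\{Q,Z\}$ is a sum of forms of degrees five and six.

Only finitely many forms have appeared. We fix $\sigma\ge6$ so that all of them are bounded with respect to $\|\cdot\|_{\sigma-1}$. This gives the assertions about $\{Q,Z\}$ and $\tilde Q-Q$. By (W1) and (W4), the vector field $X(u)$ differs from the Hamiltonian vector field of $H^{\le4}$ by at most $C\|u\|_\sigma^4$ in the norm $\|\cdot\|_{\sigma-1}$. The differential of $\tilde Q$ at $u$ has norm at most $C\|u\|_\sigma$ with respect to $\|\cdot\|_{\sigma-1}$. Along a solution we thus have
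\begin{equation*}
\frac d{dt}\tilde Q(u)=\{\tilde Q,H^{\le4}\}(u)+\bigO(\|u\|_\sigma^5)=\{Q,Z\}(u)+\bigO(\|u\|_\sigma^5)\;,
\end{equation*}
which completes the proof of Lemma \ref{nf}. \qed

\end{document}
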